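\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\ind}{\operatorname{ind}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{situ}[thm]{Situation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[$SO(3)$-Floer homology and immersed Lagrangians]{$SO(3)$-Floer homology of 3-manifolds with boundary: the immersed case over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The flat connections on a 3-manifold with two boundary components, for an $SO(3)$ bundle nontrivial on both, form an immersed Lagrangian submanifold. We construct on it a bounding cochain with integer coefficients, unique up to gauge equivalence. We prove that the Floer homology of two such objects is the integral instanton homology of the glued manifold. This removes the embeddedness hypothesis from the theorem of Daemi, Fukaya and Lipyanskiy. For such manifolds it proves, over $\Z$, the version of the Atiyah--Floer conjecture that Fukaya announced over $\Z_2$. No virtual technique is used.
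\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a compact connected oriented 3-manifold whose boundary $\Sigma=\Sigma_0\sqcup\Sigma_1$ has two components. Let $\cE$ be an $SO(3)$ bundle on $M$ that is nontrivial on each $\Sigma_i$. We write $R(M)$ and $R(\Sigma)$ for the spaces of flat connections modulo determinant one gauge transformations. The second is a closed monotone symplectic manifold. We assume that $\Sigma_0$ and $\Sigma_1$ are not both tori, so that $\dim R(\Sigma)\ge 6$. For two tori see Remark \ref{rem:tori}.

We call $M$ \emph{regular} if $H^1(M;\ad)$ has dimension $\frac12\dim R(\partial M)$ at every flat connection. Then $R(M)\to R(\Sigma)$ is a Lagrangian immersion. We call $M$ \emph{generic} if moreover all self-intersections are transverse double points.

Two such manifolds $M_1,M_2$, with the same boundary and the same bundle on it, give a closed manifold $Y=M_1\cup_\Sigma -M_2$. Let $I(Y,\cE)$ be its relatively $\Z_4$-graded instanton homology with integer coefficients. As in \cite{DFL}, the gauge group is enlarged by the class dual to $\Sigma_0$, so the flat connections are the points of $R(M_1)\times_{R(\Sigma)}R(M_2)$. If they are nondegenerate, weighting each instanton by $T^{\rm energy}$ gives a version $I(Y,\cE;\Lambda_0^{\Z})$ over the Novikov ring
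\[
\Lambda_0^\Z=\Big\{\sum n_iT^{\lambda_i}\ \Big|\ n_i\in\Z,\ 0\le\lambda_i\to\infty\Big\}.
\]

We prove the following.

\begin{thm}\label{main}
\begin{enumerate}
\item If $M$ is generic, then $R(M)$ has a bounding cochain $b_M$ over $\Z$. It is a finite sum $\sum n_xT^{a(x)}x$ over ordered double points $x$, with $n_x\in\Z$. Its gauge equivalence class depends only on $(M,\cE)$.
\item If $M_1$ and $M_2$ are generic, there is an isomorphism of relatively $\Z_4$-graded abelian groups
\begin{equation}\label{glue}
I(Y,\cE)\cong HF\big((R(M_1),b_{M_1}),(R(M_2),b_{M_2})\big).
\end{equation}
If $R(M_1)$ and $R(M_2)$ meet transversally and away from their double points, \eqref{glue} also holds over $\Lambda_0^\Z$.
\item We have $b_M=0$ unless some double point carries a generator of degree $1$ and positive action. In particular $b_M=0$ if $R(M)$ is embedded.
\item For arbitrary $M$, the perturbed Lagrangians of Subsection \ref{ss:flat} carry integral bounding cochains for which \eqref{glue} holds over $\Z$. There is an example in which $0$ is also a bounding cochain but makes \eqref{glue} false.
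\end{enumerate}
\end{thm}

Degree, action, bounding cochains and gauge equivalence are defined in Sections \ref{s:bc}--\ref{s:rep}. The isomorphisms come from homotopy equivalences of free complexes, so $\Z$ may be replaced by any commutative ring.

Fukaya stated (1), (2) and the embedded case of (3) with $\Z_2$ coefficients in \cite[Theorem 1.1]{F1}, as an $SO(3)$ version of the conjecture of Atiyah and Floer \cite{At}; see also \cite{DF}. His argument uses moduli spaces that mix instantons with holomorphic curves. Their Fredholm theory and virtual chains were deferred to later papers, and to our knowledge have not appeared. Xu \cite{Xu} proved a compactness theorem in this direction.

The case of mapping tori is due to Dostoglou and Salamon \cite{DS}. The strongest result we know is that of Daemi, Fukaya and Lipyanskiy \cite{DFL}. They prove \eqref{glue} over $\Z$ when $\Sigma$ has two components and both Lagrangians are \emph{embedded}, in which case there are no bounding cochains. Wuebben \cite{Wu} has since studied the naturality of that isomorphism for framed instanton homology.

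We deduce Theorem \ref{main} from \cite{DFL}. A Heegaard splitting of $M$ exhibits $R(M)$ as a geometric composition of embedded monotone correspondences. What is needed is therefore a composition theorem over $\Z$ in which the composition is only immersed. This is Theorems \ref{unob} and \ref{rep}, and they occupy most of the paper. For embedded compositions the result is due to Wehrheim--Woodward \cite{WW1} and Lekili--Lipyanskiy \cite{LL}. For immersed compositions Fukaya \cite{F2} proved it in great generality with real coefficients, using Kuranishi structures; that method does not see torsion. Lagrangian Floer theory over $\Z$ for embedded Lagrangians is developed by virtual methods in \cite{Ra}. Classical constructions for immersed Lagrangians, such as \cite{AB}, impose a positivity condition on the double points, which we do not have.

Several ideas below are borrowed.
\begin{itemize}
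\item Finding $b$ by requiring the fundamental class to be closed is Fukaya's cyclic element argument \cite[Proposition 3.5]{F1}.
\item Our triangles are folded forms of the diagram of \cite{LL}, used as in \cite{F1,F2}.
\item The rearrangement of handles in Section \ref{s:glue} is that of Floer field theory \cite{WW2}.
\item Discarding non-simple discs by monotonicity goes back to Biran--Cornea \cite{BC}. We use Perrier's extension \cite{Pe} of Lazzarini's theorem \cite{La}.
\end{itemize}
The new point is Lemma \ref{tree}, together with its consequence Proposition \ref{bdry}. If every corner is weighted by its action, a monotone immersed Lagrangian has no bubble trees of negative dimension, whatever the indices of its double points. Ordinary transversality then suffices, and all counts are integers. Subsection \ref{ss:open} lists the parts of the program of \cite{F1} that remain open.

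\section{Bounding cochains with integer coefficients}\label{s:bc}

We use without proof the standard analysis of holomorphic discs with corners and clean asymptotics: index formula, compactness, gluing of regular solutions, and orientations from relative spin structures. See \cite{AJ,FOOO,IS,Sch}. Signs follow \cite{FOOO}, where a cochain of degree one is inserted without sign.

\subsection{Degree and action}

\begin{situ}\label{sit:X}
Every symplectic manifold $X$ below is closed and simply connected. It satisfies $[\omega]=2c_1(X)$, and $c_1(X)$ is divisible by $2$. Thus $X$ is spin and spheres have area in $4\Z$. We also fix an oriented real vector bundle $E_X$ on $X$; on a product we take the direct sum. A point is allowed.
\end{situ}

Let $\gamma$ be a loop in the bundle of Lagrangian Grassmannians of $X$. Choose a disc $w$ bounding its projection, with Maslov index $\mu(w)$. The pair $(\area(w)-\mu(w),\ \mu(w)\bmod 4)$ does not depend on $w$. It is the holonomy along $\gamma$ of a connection on a principal $\R\times\Z_4$ bundle.

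\begin{defn}
A \emph{brane} $L$ is a Lagrangian immersion $\iota:\tilde L\to X$ of a closed manifold, with a parallel section of this principal bundle along the Gauss map and a spin structure on $T\tilde L\oplus\iota^*E_X$.
\end{defn}

The section combines a $\Z_4$-grading \cite{Se}, which orients $\tilde L$, with a primitive. It exists if and only if $\area(w)=\mu(w)\in4\Z$ for all discs $w$ bounding loops in $\tilde L$. It can be shifted by $\R\times\Z_4$ on each component.

Let two branes have clean fiber product. Each component $x$ of the fiber product has a degree $|x|\in\Z_4$, a number $\delta(x)\in\R$ and an orientation local system $o_x$. Twisting one of the spin structures by a real line bundle twists $o_x$ by the same bundle. For a brane paired with itself, the diagonal has $|x|=0$, $\delta(x)=0$ and $o_x$ trivial.

Consider a punctured disc $u$ with inputs on $x_1,\dots,x_k$ and output on $y$, the limits being free to move in these components. Let $\ind u$ be its Fredholm index minus $\dim y$. The index formula reads
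\begin{equation}\label{index}
\ind u=\area(u)+\delta(y)-\sum\delta(x_i),\qquad \ind u\equiv|y|-\sum|x_i|\pmod4 .
\end{equation}

A \emph{generator} is a component $x$ with an integer $d(x)$ lifting $|x|$. We call $d(x)$ its \emph{degree} and $a(x)=d(x)-\delta(x)$ its \emph{action}. We use two facts constantly.
\begin{itemize}
\item Two generators on the same component differ in degree and in action by the same multiple of $4$.
\item If the inputs of a possibly nodal disc $u$ are generators, there is a unique generator $y$ at the output with
\begin{equation}\label{action}
a(y)=\area(u)+\sum a(x_i),\qquad\text{and then}\qquad \ind u=d(y)-\sum d(x_i).
\end{equation}
\end{itemize}

\subsection{Polygons}

Let $L$ be a brane of dimension at least $3$ whose self-intersections are transverse double points. Then $\tilde L\times_X\tilde L$ consists of the diagonal and finitely many ordered pairs $(p,q)$, which we also call double points. Put
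\[
V^d=V^d(L)=\bigoplus o_x ,
\]
the sum being over the generators $x$ at double points with $d(x)=d$ and $a(x)>0$. This is a free abelian group of finite rank. We fix a basis of each $o_x$.

A \emph{polygon} is a nonconstant $J$-holomorphic disc of finite energy whose boundary lifts to $\tilde L$ except at finitely many \emph{corners}, where the lift jumps. It is \emph{simple} if its injective points are dense.

\begin{thm}[{\cite[Corollary 1]{Pe}}]\label{perrier}
For $L$ as above and generic compatible $J$, every polygon has the form $v\circ\pi$. Here $v$ is a simple polygon, and $\pi$ is a holomorphic map of the disc to itself which restricts to a covering of the boundary circle.
\end{thm}

Simple polygons are regular for generic $J$, by the usual perturbation near an injective point. We fix $J$ with both properties.

A \emph{tree} is a stable nodal $J$-holomorphic disc with boundary on $L$, possibly with sphere components and constant components. It has one boundary marked point called the root. Its other marked points, the leaves, are corners labelled by generators of $V^1$. The lift of the boundary may jump only at marked points and nodes. A single leaf is counted as a \emph{trivial} tree.

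The \emph{weight} $w(\tau)>0$ of a tree $\tau$ is its area plus the actions of its leaves. By \eqref{action} the root carries a generator of action $w(\tau)$. We call its degree $d(\tau)$.

\begin{lem}\label{tree}
If the root of $\tau$ lies on the diagonal, then $d(\tau)=w(\tau)\ge4$. If it lies at a double point and $\tau$ is nontrivial, then $d(\tau)\ge2$, with equality only if $\tau$ is a single simple polygon.
\end{lem}

\begin{proof}
On the diagonal the action equals the degree and lies in $4\Z$. This gives the first claim.

The weights lie in finitely many cosets of $4\Z$, so we may prove the second claim by induction on the weight. Suppose that some tree $\tau'$, possibly trivial, has its root at the same ordered double point and has smaller weight. Then $d(\tau)\ge d(\tau')+4\ge5$, and we are done. So assume that there is no such $\tau'$.

Then $\tau$ has no sphere component and no node at which the lift is continuous. Otherwise we could delete the part beyond such a node, which has positive weight, contract the constant components that become unstable, and obtain a tree $\tau'$.

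Let $u$ be the component containing the root. Let $\tau_1,\dots,\tau_m$ be the trees, possibly trivial, attached at its other corners, in boundary order.

Suppose that $u$ is constant. Then $m\ge2$ by stability. Only two sheets of $L$ pass through the image of $u$, so the corners alternate between $(p,q)$ and $(q,p)$, where $(p,q)$ is the root. Hence $\tau_1$ has root $(p,q)$ and smaller weight. This is excluded.

Suppose that $u=v\circ\pi$ as in Theorem \ref{perrier}, with $\deg\pi\ge2$. The corners of $u$ are the preimages of the corners of $v$. Take the image of the root as the root of $v$, and let $r$ be the number of other corners of $v$. The first $r$ corners of $u$ after the root map to these in order. So $v$ with $\tau_1,\dots,\tau_r$ attached is a tree with the same root and smaller weight. This too is excluded.

Thus $u$ is simple, hence regular. By \eqref{action} it lies in a moduli space of dimension
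\[
d(\tau)-2-\sum_{i=1}^m\big(d(\tau_i)-1\big)\ \ge\ 0 .
\]
By induction $d(\tau_i)\ge2$ unless $\tau_i$ is trivial, in which case $d(\tau_i)=1$. The claim follows.
\end{proof}

Let $y$ be a generator of $V^2$, and consider the trees with root $y$. Their area and number of leaves are bounded in terms of $a(y)$. By Gromov compactness and Lemma \ref{tree} they form a finite set of regular simple polygons, which we call \emph{rigid}. Counting them with signs gives maps $\fm_k:(V^1)^{\otimes k}\to V^2$ for $k\ge0$, almost all zero.

\begin{defn}
An element $b=\sum b_xx\in V^1$ is a \emph{bounding cochain} if
\[
\fm(b):=\sum_{k\ge0}\fm_k(b,\dots,b)=0 .
\]
\end{defn}

This is the Maurer--Cartan equation of \cite{AJ} for $\sum b_xT^{a(x)}x$. It has no component along the diagonal, because a tree rooted there would contribute a cochain on $\tilde L$ of degree $2-w(\tau)<0$. If $L$ is embedded, of any dimension, we put $V^d=0$ and $b=0$.

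\subsection{Presentations}

Let $A\subset X'\times X$ and $B\subset X'$ be embedded branes with $A$ transverse to $B\times X$. Then $\tilde L=A\cap(B\times X)\to X$ is a Lagrangian immersion $L$. We call $(A,B)$ a \emph{presentation} of $L$ if $L$ is embedded, or has dimension at least $3$ and only transverse double points. The fiber product of $A$ and $B\times L$ is then clean and equal to $\tilde L\times_X\tilde L$.

\begin{lem}\label{induced}
Up to isomorphism, $L$ has a unique brane structure for which every diagonal component $x$ of the pair $(A,B\times L)$ has $|x|=0$, $\delta(x)=0$ and $o_x$ trivial.
\end{lem}

\begin{proof}
Let $w$ be a disc in $X$ bounding a loop in $\tilde L$. Choose a disc $w'$ in $X'$ bounding the projection of this loop to $B$. Along the loop, $TA$ and $TB\times TL$ intersect in constant dimension. So they give $(w',w)$ the same Maslov index, and
\[
\mu_L(w)=\mu_A(w',w)-\mu_B(w')=\area(w)\in4\Z .
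\]
Next, $T\tilde L\oplus TX'\cong TA\oplus TB$ and $X'$ is spin. Hence $w_2(\tilde L)=\iota^*w_2(E_X)$, and $L$ has a brane structure. On each component of $\tilde L$, exactly one shift makes $|x|$ and $\delta(x)$ vanish. Exactly one twist of the spin structure makes $o_x$ trivial.
\end{proof}

A presented Lagrangian always carries this \emph{induced} structure.

\section{Moduli spaces of strips and triangles}\label{s:mod}

An \emph{object} is an embedded brane, or a product of an embedded brane with a triple $(L,J,b)$, where $L$ and $J$ are as in Section \ref{s:bc} and $b\in V^1(L)$. It is \emph{unobstructed} if it is embedded or $\fm(b)=0$. We use two kinds of pairs of objects.
\begin{itemize}
\item A pair is \emph{transverse} if the objects meet transversally and away from the double points of their immersed factors. Its complex $C^d$ is spanned by all generators of degree $d\in\Z$.
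\item A pair is \emph{matched} if it is $(A,B\times L)$ for a presentation $(A,B)$ of $L$, or if it is $((L,J,b),(L,J',b'))$ for a single brane $L$. Let $e_j$ be the generator of degree and action $0$ on the $j$-th diagonal component. For $d=0,1,2$ we let $C^d$ be spanned by the generators of degree $d$ and positive action at double points, together with the $e_j$ when $d=0$.
\end{itemize}

We consider strips for any such pair, and triangles in the following situation.

\begin{situ}\label{sit:tri}
$(A,B)$ is a presentation of $L$ in $X$, and $L$ is equipped with $J$ and $b$. Further, $N$ is an embedded brane in $X''$ and $K$ is an object in $X''\times X$. One of the following holds.
\begin{enumerate}
\item[(T)] The pair $(N\times L,K)$ is transverse.
\item[(M)] The pair $(N\times L,K)$ is matched. Moreover, either $L$ is embedded, or $X''$ is a point and $K=(L,J',b')$.
\end{enumerate}
A \emph{forward triangle} is a map to $X''\times X\times X'$ from a disc with three boundary punctures, whose arcs are labelled $N\times A$, $N\times L\times B$, $K\times B$. Its inputs belong to the pairs $(A,L\times B)$ and $(N\times L,K)$, and its output to $(N\times A,K\times B)$.

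In case (T) we also use \emph{backward triangles}, with arcs labelled $K\times B$, $N\times A$, $N\times L\times B$. Their inputs belong to $(K\times B,N\times A)$ and $(A,L\times B)$, and their output to $(K,N\times L)$.
\end{situ}

The pairs $(N\times L,K)$ and $(N\times A,K\times B)$ have the same fiber product.

We use domain dependent almost complex structures, translation invariant on strips and on ends, subject to two conditions.
\begin{itemize}
\item Near an arc with an immersed factor $(L,J,b)$, the structure is the product of $J$ with a structure on the complementary factor.
\item At the end of a triangle where $N$, respectively $B$, occurs on both sides, it is the product of the structure chosen for the pair with a constant structure on $X''$, respectively $X'$.
\end{itemize}
So at a corner, or at such an end, the component of the map in the complementary factor extends smoothly. We put no constraint on its value there. For backward triangles this adds the constant $\dim B$ to the index. We absorb it by shifting degrees and $\delta$ at the output, so that \eqref{action} still holds.

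Away from the boundary the structures are unrestricted, apart from the conditions at the ends. For generic choices, all nonconstant strips and triangles are therefore regular, with any corners \cite{FHS}. Any regular choices for the three pairs extend to a regular choice on the triangle.

Constant maps need a separate argument. Call a corner, or an input at a double point of a matched pair, a \emph{letter}.

\begin{lem}\label{const}
A constant strip or triangle with at most one letter is regular. Constant strips with one corner and a diagonal input identify the degree, $\delta$ and $o_x$ of each double point $x$ of a matched pair with those of $x$ as a double point of the immersed brane. Constant triangles identify these data for $(N\times L,K)$ and $(N\times A,K\times B)$, and likewise for the reversed pairs.
\end{lem}

\begin{proof}
An element of the kernel of the linearized operator has zero energy, by Stokes' formula. So the kernel is the intersection of the tangent spaces of the boundary conditions. A constant strip without corners is then regular, by cleanness.

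Suppose there are three boundary conditions $\Lambda_0,\Lambda_1,\Lambda_2$, in a space of dimension $2m$. We claim that the operator is surjective if
\begin{equation}\label{triple}
\sum_{i<j}\dim(\Lambda_i\cap\Lambda_j)=m+2\dim(\Lambda_0\cap\Lambda_1\cap\Lambda_2).
\end{equation}
A triple of Lagrangian subspaces is a direct sum of triples of lines in planes. Equation \eqref{triple} says that no summand consists of three distinct lines. For a split complex structure, each summand is then the problem for a constant strip or a constant disc, with removable punctures. These are surjective. The index and the kernel do not depend on the complex structure, so the claim follows.

Let $n,n',n''$ be half the dimensions of $X,X',X''$, and let $L_p$ be the sheet of $L$ through $p$. We check \eqref{triple} in each case.
\begin{itemize}
\item For a strip with one corner and boundary conditions $A$, $B\times L_p$, $B\times L_q$, the pairwise intersections have dimensions $n,n',0$.
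\item For a triangle without corners whose input for $(A,L\times B)$ is on the diagonal, let $c$ be the dimension of the corresponding component for $(N\times L,K)$. The pairwise intersections have dimensions $n''+n$, $c+n'$ and $c$. The triple intersection has dimension $c$.
\item For a strip with one corner for $(L,L)$, and for a triangle whose only letter is its input for $(A,L\times B)$, two of the boundary conditions coincide and the third is transverse to them.
\end{itemize}
In all these cases $\ind=0$ and the area is $0$. Formula \eqref{index} and the orientation of the kernel give the stated identifications.

The remaining case is a triangle with one corner and diagonal inputs. Its index is $0$ by \eqref{index} and the identifications just made, and its kernel is $0$.
\end{proof}

In particular, a matched pair has $C^0=\bigoplus\Z e_j\oplus V^0$, $C^1=V^1$ and $C^2=V^2$. In case (M) the pair $(N\times A,K\times B)$ is again matched.

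Let $\mathbf x$ be generators of the complexes at the inputs. Let $y$ be a generator of the complex at the output, lying at an isolated point. We denote by $\cM(\mathbf x;y)$ the space of holomorphic strips or triangles with these asymptotics which satisfy \eqref{action}. They may have any number of corners labelled by generators of $V^1$ on the arcs with an immersed factor. Strips are taken modulo translation, and constant strips without corners are omitted. The expected dimension is
\[
d(y)-\sum d(x_i)-\epsilon,\qquad \epsilon=1\text{ for strips},\quad\epsilon=0\text{ for triangles}.
\]

\begin{prop}\label{bdry}
Suppose that the inputs at matched pairs have degree $0$ or $1$. If the expected dimension of $\cM(\mathbf x;y)$ is negative, it is empty. If it is $0$, it is a finite set of regular points. If it is $1$, then $\cM(\mathbf x;y)$ is the interior of a compact oriented $1$-manifold whose boundary consists of the following.
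\begin{enumerate}
\item[(a)] Two rigid solutions, joined at an isolated generator at one of the ends.
\item[(b)] A rigid solution with one corner at a generator of $V^2$, with a rigid polygon attached there.
\item[(c)] For triangles in case {\rm(M)}: a constant triangle with diagonal inputs and output $e_j$, followed by a rigid strip starting from $e_j$.
\end{enumerate}
\end{prop}

\begin{proof}
The area and the number of corners are bounded by \eqref{action}. Consider an element of the moduli space or a Gromov--Floer limit of such elements. It consists of \emph{main components}, namely strips and at most one triangle, with bubbles attached. Proceeding from the inputs, give the output of each main component the generator determined by \eqref{action}, counting the weights of its bubbles. At matched pairs all these generators have action at least $0$.

Fix a main component $u$. Bubble trees attached at interior points, or at boundary points where the lift does not jump, have weight in $4\Z_{>0}$. Let $4\sigma(u)$ be their total weight. Every other bubble tree is attached at a corner of $u$. Its projection to the immersed factor is a tree, possibly trivial, and its area in the other factors lies in $4\Z_{\ge0}$. Let $z_i$ be the resulting generators at the corners of $u$. By Lemma \ref{tree}:
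\begin{itemize}
\item $a(z_i)>0$ and $d(z_i)\ge1$;
\item $d(z_i)=1$ only if no bubble is attached there;
\item $d(z_i)=2$ only if the bubble is a single rigid polygon, constant in the other factors.
\end{itemize}

Suppose that $u$ is regular, has an isolated output, and is not a constant strip without corners. Forgetting its bubbles and the matching conditions at its inputs, $u$ lies in a manifold of some dimension $\dim_u\ge0$. We obtain
\begin{equation}\label{count}
d(\mathrm{out})-\sum d(\mathrm{in})=\epsilon+\dim_u+\sum_i\big(d(z_i)-1\big)+4\sigma(u).
\end{equation}

A constant map whose output belongs to a transverse pair avoids the double points, so it has no letter. By Lemma \ref{const}, the main components not covered by \eqref{count} are thus of four types. We examine them in order along the configuration, and show at the same time that all generators at matched pairs have degree at least $0$.

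(i) \emph{$u$ is a constant strip without corners.} By stability $\sigma(u)\ge1$, so $u$ raises the degree by at least $4$.

(ii) \emph{The output is on the diagonal and has positive action.} Then its degree is at least $4$.

(iii) \emph{$u$ is constant, has two or more letters, and has an isolated output $(p,q)$.} Only two sheets pass through the double point. So the letters, read along the boundary, are $(p,q),(q,p),\dots,(p,q)$. Each has positive action. Thus the output lies on the same component as the first letter and has larger action. That letter has degree at least $0$, so the output has degree at least $4$.

(iv) \emph{The output is on the diagonal and has action $0$.} Then $u$ is constant, with no corners or bubbles, and its inputs have action $0$. By stability it is the triangle in (c). It satisfies \eqref{count} with right hand side $0$.

We claim that (i)--(iii) do not occur. Suppose first that the final output belongs to a matched pair. Once a generator of degree at least $4$ appears, all later ones have degree at least $4$, by \eqref{count} and (i)--(iii). This contradicts $d(y)\le2$.

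Suppose next that the final output belongs to a transverse pair. Then (ii) and (iii) can occur only in the chain of strips at the end for $(A,L\times B)$. That chain would start in degree at most $1$ and finish in degree at least $4$. No component outside that chain lowers the degree. So any of (i)--(iii) would make the expected dimension at least $3$. This proves the claim.

Summing \eqref{count} over the $k$ main components, the expected dimension equals
\[
(k-1)+\sum_u\Big(\dim_u+\sum_i(d(z_i)-1)+4\sigma(u)\Big).
\]
All terms are nonnegative. So there are no configurations in negative dimension, and no degenerate ones in dimension $0$. In dimension $1$ the degenerate ones are exactly (a), (b) and (c).

In each of these the pieces are regular. In (a) and (b) they meet at a transverse intersection point, in the only factor in which gluing takes place. In (c) the constant triangles form a family that evaluates diffeomorphically onto the diagonal component, so the matching is transverse. By the gluing theorem each configuration is the limit of exactly one end of $\cM(\mathbf x;y)$.
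\end{proof}

We count a rigid solution with its sign, multiplied by the coefficients of the relevant cochains $b$ at its corners. Counting strips defines $\partial:C^d\to C^{d+1}$, which strictly increases the action. For a matched pair it is defined for $d=0,1$.

The boundary points of type (b) with a given main component and given degree two corner $z$ contribute a multiple of the coefficient of $z$ in $\fm(b)$. Hence they cancel if the objects are unobstructed, and then $\partial^2=0$ by (a).

For a transverse pair of unobstructed objects, $C$ is $4$-periodic. Its homology, regarded as $\Z_4$-graded, is the \emph{Floer homology} $HF$. Multiplying the matrix entry from $x$ to $y$ by $T^{a(y)-a(x)}$ gives the version over $\Lambda_0^\Z$. For a pair that is not transverse, we first move one object, with its $J$ and $b$, by a generic Hamiltonian diffeomorphism. For embedded branes this is the theory of Oh \cite{Oh}, and over $\Z$ it is invariant under Hamiltonian isotopy.

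\section{Unobstructedness and representability}\label{s:rep}

Let $(A,B)$ be a presentation of $L$. Fix $J$ and a regular choice of almost complex structures for the matched pair $(A,B\times L)$. For $b\in V^1$ we write $\partial_b$ for the operator of this pair, and we put $e=\sum_je_j$.

\begin{thm}\label{unob}
There is a unique $b\in V^1$ with $\partial_be=0$. It is a bounding cochain.
\end{thm}

\begin{proof}
Let $x$ be a generator of $V^1$. For a strip from some $e_j$ to $x$, the area and the actions of the corners add up to $a(x)$. So either all its corners have action less than $a(x)$, or it is the constant strip with the single corner $x$. The latter is regular and rigid by Lemma \ref{const}. Therefore
\[
\langle\partial_be,x\rangle=\pm b_x+p_x(b),
\]
where $p_x$ is an integer polynomial in the $b_z$ with $a(z)<a(x)$. By induction on the action, these equations have a unique integer solution.

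Suppose that $\fm(b)\ne0$. Let $y$ be a generator of least action with $\langle\fm(b),y\rangle\neq0$. We count the boundary of the one dimensional space $\bigcup_j\cM(e_j;y)$.

Type (a) contributes $\pm\langle\partial_b\partial_be,y\rangle=0$. Type (b), with degree two corner $z$, contributes a multiple of $\langle\fm(b),z\rangle$, and $a(z)\le a(y)$. If $a(z)<a(y)$, this is zero by the choice of $y$. If $a(z)=a(y)$, the strip is constant and has no other corner, so $z=y$ and the contribution is $\pm\langle\fm(b),y\rangle$. The total must vanish, a contradiction.
\end{proof}

Call a map between complexes with the same generators \emph{triangular} if it sends each generator $x$ to $\pm x$ plus generators of the same degree and strictly larger action. A triangular map is invertible over $\Z$, and also over $\Lambda_0^\Z$ once the powers of $T$ are inserted. By a chain map we mean a map commuting with $\partial$ up to a sign that depends only on the degree.

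\begin{thm}\label{rep}
In Situation \ref{sit:tri}, let $b$ be the cochain of Theorem \ref{unob} and let $K$ be unobstructed. In case {\rm(T)} there are triangular chain maps
\begin{align*}
C(N\times(L,b),\,K)&\longrightarrow C(N\times A,\,K\times B),\\
C(K\times B,\,N\times A)&\longrightarrow C(K,\,N\times(L,b)).
\end{align*}
In case {\rm(M)} the first map exists on the two-term complexes $C^0\to C^1$. These statements hold for any regular almost complex structures on source and target.
\end{thm}

\begin{proof}
Define $\Phi(x)$ by counting rigid forward triangles with inputs $e$ and $x$. In case (M) we add to $\Phi(e_j)$ the term $\pm e_j$ given by the oriented family of constant triangles.

By \eqref{action}, the output of a triangle has larger action than $x$ unless the triangle is constant and has no corners. In that case the output is $x$. This constant triangle is regular by Lemma \ref{const}. So $\Phi$ is triangular.

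Apply Proposition \ref{bdry} to the one dimensional spaces with inputs $e$ and $x$, where $x\in C^0$ in case (M).
\begin{itemize}
\item Breaking at the input $x$ gives $\Phi\partial x$.
\item Breaking at the output, together with type (c), gives $\partial\Phi x$.
\item Breaking at the input $e$ contributes zero, because $\partial_be=0$.
\item Type (b) contributes zero, because $b$ and the cochain of $K$ are bounding cochains.
\end{itemize}
Thus $\Phi$ is a chain map. The second map is obtained in the same way from backward triangles.
\end{proof}

\begin{defn}\label{gauge}
Two bounding cochains $(J,b)$ and $(J',b')$ on a brane $L$ are \emph{gauge equivalent} if the matched pair $((L,J,b),(L,J',b'))$ has a cycle of the form $\sum_j\pm e_j+h$ with $h\in V^0$.
\end{defn}

Such a cycle is a morphism between the two objects that is congruent to the identity modulo positive powers of $T$. The signs are the automorphisms $\pm1$ of the spin structures on the components of $\tilde L$. Using this cycle in place of $e$, the proof of Theorem \ref{rep} shows that the two objects have isomorphic complexes with every transverse unobstructed object.

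\section{The gluing isomorphism}\label{s:glue}

\subsection{Flat connections and decompositions}\label{ss:flat}

All closed surfaces below carry the nontrivial bundle. We recall some standard facts; see \cite{WW2} and the references there.

Let $S$ be connected of genus $g$. If $g=1$, then $R(S)$ is a point. If $g\ge2$, it is closed and simply connected of dimension $6g-6$, with $\pi_2=\Z$, and $c_1$ is twice a generator. After multiplying the Atiyah--Bott form by a constant independent of $g$, we are in Situation \ref{sit:X}. Let $\ad_S$ be the rank three bundle on $R(S)$ obtained by restricting the universal bundle to a point of $S$. We take $E_{R(S)}=\ad_S^{\oplus g}$.

A \emph{compression body} $C$ is obtained from $S_-\times[0,1]$, with $S_-$ connected, by attaching $k\ge0$ one-handles to one side. Call its other boundary $S_+$. It is regular, and $R(C)$ embeds in $R(S_+)$. Moreover $R(C)$ is the bundle over $R(S_-)$ associated with $\ad_{S_-}$ whose fiber is $SU(2)^k$, with the conjugation action. Hence $R(C)$ is simply connected.

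The bundles $\ad_{S_\pm}$ have isomorphic pullbacks $\ad$ to $R(C)$, and the vertical tangent bundle is $\ad^{\oplus k}$. So
\[
w_2(R(C))=k\,w_2(\ad)=(g_-+g_+)\,w_2(\ad).
\]
Thus $R(C)$ is an embedded brane, unique up to shift. For $k=0$ it is the diagonal $\Delta_{S_-}$.

Call a cobordism $P$ between connected surfaces \emph{tame} if it is regular and $R(P)$ is embedded, connected and simply connected. Suppose that $M=P_1\cup\dots\cup P_r$ is a chain of tame cobordisms from $\Sigma_0$ to $\Sigma_1$, glued along connected surfaces $S_1,\dots,S_{r-1}$. Put
\begin{equation}\label{pres}
X'=\prod_i R(S_i)\times R(-S_i),\qquad A=\prod_iR(P_i),\qquad B=\prod_i\Delta_{S_i}.
\end{equation}

The stabilizer of a flat connection on $S_i$ is $\pm1$, and this extends over each piece. The determinant one gauge group of $S_i$ is connected. Therefore $R(M)=A\cap(B\times R(\Sigma))$. Since $H^0(S_i;\ad)=0$, the Mayer--Vietoris sequence identifies $H^1(M;\ad)$ with the intersection of the tangent spaces. So the intersection is transverse exactly when $M$ is regular.

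Every $M$ has a Heegaard splitting $C\cup_SC'$ into compression bodies with $\partial_-C=\Sigma_0$ and $\partial_-C'=\Sigma_1$. Applying Lemma \ref{induced} to such a splitting shows that $R(P)$ is a brane for every tame $P$. It is unique up to shift. Thus \eqref{pres} is a presentation of $R(M)$ whenever $M$ is generic.

\begin{defn}
For generic $M$, choose a decomposition into compression bodies. We let $b_M$ be the bounding cochain given by Theorem \ref{unob} for the presentation \eqref{pres}.
\end{defn}

For arbitrary $M$ we replace $A$ by $\varphi(A)$, where $\varphi$ is a Hamiltonian diffeomorphism of $X'\times R(\Sigma)$. For generic $\varphi$, which may be arbitrarily small, $(\varphi(A),B)$ is a presentation. Indeed, transversality to $B\times R(\Sigma)$ is generic. Distinct sheets through a point of $R(\Sigma)$ have distinct coordinates in $X'$. So Hamiltonians $\rho(x')H(x)$, with $\rho$ a cutoff function, move these sheets independently, and generically only transverse double points remain. We call the presented brane a \emph{perturbation} of $R(M)$. It also receives a bounding cochain from Theorem \ref{unob}.

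A \emph{move} replaces two consecutive pieces of a decomposition by their union, if this is tame, or does the reverse.

\begin{lem}\label{moves}
Any two decompositions of $M$ into compression bodies are related by moves and isotopies.
\end{lem}

\begin{proof}
Let $Q$ be the union of two compression bodies along their common negative boundary $S$. Then $R(Q)$ is the fiber product of two fiber bundles over $R(S)$ with simply connected fibers. Each of the two embeds in the moduli space of its positive boundary. So $Q$ is tame.

As a cobordism, $Q$ consists of two-handles followed by one-handles. Attaching the one-handles first gives a Heegaard splitting $Q=G\cup_FG'$, which is related to the original decomposition by two moves. Repeating this, and merging consecutive pieces with handles of the same index, turns any decomposition into a Heegaard splitting.

Two Heegaard splittings with the same partition of the boundary are isotopic after stabilization, by the Reidemeister--Singer theorem \cite{Sc}. A stabilization is a sequence of moves: split off a product, split it into a cancelling pair of handles, and merge each handle with its neighbor.
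\end{proof}

If $P=P'\cup_SP''$ with all three tame, then $(R(P')\times R(P''),\Delta_S)$ is a presentation of the embedded brane $R(P)$. A move changes \eqref{pres} by exactly the substitution made in Theorem \ref{rep} for this presentation.

\subsection{Proof of Theorem \ref{main} (1) and (3)}

Existence and the form of $b_M$ follow from Theorem \ref{unob}. Statement (3) holds because $b_M\in V^1$.

Consider two sets of choices, giving presentations $(A,B)$, $(A',B')$ and cochains $(J,b)$, $(J',b')$. Let $L'$ be the object $(R(M),J',b')$, with the brane structure induced by $(A',B')$.

Join $(A',B')$ to $(A,B)$ using Lemma \ref{moves}. An isotopy only changes the presentation by a symplectomorphism of $X'$. For a move we are in case (M) of Situation \ref{sit:tri}, with the embedded brane $R(P)$ in the role of $L$, and with $K$ the product of $L'$ and the remaining diagonals.

By Lemma \ref{const}, each move preserves the normalization of Lemma \ref{induced}, up to one overall shift. So $(A,B)$ induces the same brane structure as $(A',B')$ up to such a shift, which we remove. By Theorem \ref{rep}, the moves give a triangular isomorphism of two-term complexes
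\[
C(A',B'\times L')\cong C(A,B\times L').
\]
Theorem \ref{rep} in case (M), with $K=L'$, gives another:
\[
C((R(M),J,b),L')\cong C(A,B\times L').
\]
By the definition of $b'$, the element $\sum e_j$ is a cycle of $C(A',B'\times L')$. Its image in $C((R(M),J,b),L')$ is a cycle of the form $\sum\pm e_j+h$ with $h\in V^0$. This is the required gauge equivalence. \qed

\subsection{The embedded case}

The only gauge theory we use is the following theorem. We fix the conventions for orientations, and the choice between homology and cohomology, so that it takes this form.

\begin{thm}[{\cite[Theorem 2]{DFL}}]\label{dfl}
Let $Y=D\cup-D'$, where $D$ and $D'$ are connected and are glued along a surface $\Sigma_0\sqcup F$ with two components, on each of which $\cE$ is nontrivial. If $R(D)$ and $R(D')$ are embedded, then $I(Y,\cE)\cong HF(R(D),R(D'))$ as relatively $\Z_4$-graded abelian groups.
\end{thm}

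For the statement over $\Lambda_0^\Z$, and only there, we also use the form of this isomorphism \cite[Theorem 3.29 and its proof]{DFL}. For suitable arbitrarily small perturbations, the two complexes have the same generators, degrees and actions, and the isomorphism is induced by a triangular chain map. The action on the gauge side is the Chern--Simons functional, suitably scaled. See \cite{Wu} for a recent discussion of the details of that construction.

The signs in \cite{DFL} come from a coherent orientation: an orientation of the determinant line over each homotopy class of strips, compatible with gluing. The next lemma lets us use our signs instead.

\begin{lem}\label{signs}
Let $D,D'$ be compression bodies with negative boundary $\Sigma_0$ and positive boundary $F$ of genus at least $2$. Any two coherent orientations give $\Z$-graded complexes for $(R(D),R(D'))$ that differ only by signs of generators.
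\end{lem}

\begin{proof}
Both Lagrangians are simply connected. So the space of paths between them is connected, and its fundamental group is the quotient of $\pi_2(R(\Sigma_0))\oplus\pi_2(R(F))$ by the images of $\pi_2(R(D))$ and $\pi_2(R(D'))$. The group $\pi_2(R(D))$ surjects onto $\pi_2(R(\Sigma_0))$. Hence the quotient is generated by $\pi_2(R(F))=\Z$, and the Maslov index is injective on it.

It follows that any two generators $x,y$ are joined by exactly one homotopy class of strips of index $d(y)-d(x)$. The two orientations differ on it by a sign $s(x,y)$, and $s(x,y)s(y,z)=s(x,z)$. Fix $x_0$, and multiply each generator $x$ by $s(x_0,x)$.
\end{proof}

\subsection{Proof of Theorem \ref{main} (2)}

Let $(A_i,B_i)$ be the presentation of $L_i=R(M_i)$, or of a perturbation of it, and let $b_i$ be its bounding cochain. After moving $L_2$ and $A_2$ by a Hamiltonian diffeomorphism of $R(\Sigma)$, we may assume that $(L_1,L_2)$ is transverse. Two applications of Theorem \ref{rep} give triangular isomorphisms
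\begin{equation}\label{fold}
\begin{aligned}
C((L_1,b_1),(L_2,b_2))&\cong C((L_1,b_1)\times B_2,\ A_2)\\
&\cong C(A_1\times B_2,\ A_2\times B_1).
\end{aligned}
\end{equation}
The first uses the backward map, with $K=(L_1,b_1)$ and $X''$ a point. The second uses the forward map, with $N=B_2$ and $K=A_2$.

The last pair consists of embedded branes. By Hamiltonian invariance over $\Z$ we may now undo all perturbations. From here on we apply Theorem \ref{rep} only with $L$ and $K$ embedded. In that case its conclusion holds in integral homology without a transversality assumption, since we can move $K$ by a Hamiltonian diffeomorphism.

By Lemma \ref{moves} we may assume that both decompositions are Heegaard splittings $M_i=C_i\cup_{S_i}C_i'$, with $\partial_-C_i=\Sigma_0$. We abbreviate $R(P)$ to $P$. The last pair in \eqref{fold} is then the pair of alternate products of the cyclic sequence
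\[
(C_1,\ \Delta_{S_1},\ C_1',\ C_2',\ \Delta_{S_2},\ C_2).
\]
Theorem \ref{rep} allows us to replace three consecutive entries by their composition, or conversely, when the composition is transverse and embedded. One takes $B$ to be the middle entry and $A$ to be the product of the outer two.

Let $Q=C_1'\cup_{\Sigma_1}-C_2'$. As in Lemma \ref{moves}, $Q$ is tame and has a Heegaard splitting $G\cup_FG'$. Both $D=C_1\cup_{S_1}G$ and $-D'=G'\cup_{S_2}-C_2$ are compression bodies with negative boundary $\Sigma_0$ and positive boundary $F$. We make the substitutions
\begin{align*}
(C_1,\Delta_{S_1},C_1',C_2',\Delta_{S_2},C_2)&\rightsquigarrow(C_1,Q,\Delta_{S_2},C_2)\\
&\rightsquigarrow(C_1,G,\Delta_F,G',\Delta_{S_2},C_2)\\
&\rightsquigarrow(D,G',\Delta_{S_2},C_2)\rightsquigarrow(D,D').
\end{align*}
Each composition is transverse and embedded, because the corresponding union is tame. Therefore
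\[
HF((L_1,b_1),(L_2,b_2))\cong HF(R(D),R(D')).
\]
Now $Y=D\cup-D'$ is glued along $\Sigma_0\sqcup F$. The genus of $F$ is at least that of each $\Sigma_i$, hence at least $2$. Theorem \ref{dfl} and Lemma \ref{signs} give \eqref{glue} over $\Z$. Since perturbations were allowed, this also proves the first assertion of Theorem \ref{main} (4).

Finally, suppose that $M_1,M_2$ are generic and that $(R(M_1),R(M_2))$ is transverse. Every pair above has the same fiber product and is transverse, so no perturbation is needed. Hence $C((L_1,b_1),(L_2,b_2))$ is isomorphic to $C(R(D),R(D'))$ by a triangular map.

Compare the latter with the instanton complex in three steps: a continuation map to the perturbed Lagrangian complex, the triangular isomorphism of \cite{DFL}, and a continuation map from the perturbed instanton complex. We obtain a homotopy equivalence in which all maps and homotopies lower the action by at most $\eta$, where $\eta\to0$ with the perturbation. The unperturbed actions lie in finitely many cosets of $4\Z$. So for small $\eta$ these maps do not lower the action at all. Inserting powers of $T$ gives a homotopy equivalence over $\Lambda_0^\Z$. \qed

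\begin{rem}\label{rem:tori}
If both $\Sigma_i$ are tori, $R(\Sigma)$ is a point and a regular $R(M)$ is a finite set. The natural bounding cochain is then the differential of $C(A,B)$, viewed as an endomorphism of the group generated by $R(M)$. The Floer complex of a pair is $C(A_1,B_1)\otimes C(B_2,A_2)$. This is the last complex in \eqref{fold}, by the K\"unneth formula. The rest of the proof applies after stabilizing, so \eqref{glue} holds in this case too.
\end{rem}

\section{Concluding remarks}

\subsection{The bounding cochain cannot be omitted}

The introduction of \cite{F1} suggests, heuristically, that connected sums with Poincar\'e spheres should give $b_M\neq0$. For tangles, related phenomena appear in \cite{CHKK,Sm}. The following variant of that suggestion completes the proof of Theorem \ref{main} (4).

\begin{prop}
Let $M_0$ be the compression body from a torus to a surface of genus $2$, let $Y_0$ be the Poincar\'e sphere, and put $M=M_0\#Y_0$. There are arbitrarily small perturbations $L$ of $R(M)$ for which $0$ is a bounding cochain, but \eqref{glue} fails with $0$ in place of $b_M$. In particular $b_M$ is not gauge equivalent to $0$.
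\end{prop}

\begin{proof}
Write $M=W\cup_{T^2}M_0$ with $W=(T^2\times[0,1])\#Y_0$, and take a Heegaard splitting $W=C\cup_SC'$. We use the decomposition $(C,C',M_0)$.

The space $R(C)\cap R(C')=\operatorname{Hom}(\pi_1Y_0,SU(2))$ consists of a point and two copies of $SO(3)$. The intersection is clean, by Mayer--Vietoris and the nondegeneracy of the flat connections on $Y_0$. Perturbing $R(C)$ by a Morse function on it leaves $r\ge9$ transverse points $x_j'$. The composition is now $r$ copies of the sphere $L_0=R(M_0)$.

Perturb further by a small Hamiltonian $\sum_j\rho_j(x')H_j(x)$, where $\rho_j$ is a cutoff function near $x'_j$ and $H_j$ is generic. Then $L$ is a union of $r$ embedded Hamiltonian images of $L_0$, with transverse double points. A polygon with one corner would have its boundary on a single embedded component, which is impossible. So $\fm_0=0$, and $0$ is a bounding cochain.

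Let $M_2$ be the compression body with $M_0\cup-M_2=T^3$. Then $R(M_2)$ meets $L_0$ transversally in one point. A strip without corners stays on one component of $L$, so $HF((L,0),R(M_2))\cong\Z^r$. On the other hand $M\cup-M_2=T^3\#Y_0$. Its instanton homology is the framed instanton homology of $Y_0$, which has rank $1$ by \cite{Sca}.
\end{proof}

\subsection{What remains open}\label{ss:open}

The statement in \cite{F1} allows any even number of boundary components, while we treat two. With more components, the instanton complex in \eqref{glue} is a quotient by a larger group of involutions, and Theorem \ref{dfl} is not available for it. Sections \ref{s:bc}--\ref{s:rep} involve no such restriction.

Our $b_M$ is defined by holomorphic strips. The one proposed in \cite{F1} is defined by instantons on $M\times\R$, and we have not compared the two. We also do not construct the $A_\infty$ functor of \cite{F1}. Finally, nothing here applies to the original conjecture for the trivial bundle, where $R(\Sigma)$ is singular.

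\end{document}
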